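\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=2.5cm]{geometry}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}_2}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\SP}{\mathbb{S}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\KO}{\mathrm{KO}}
\newcommand{\ko}{\mathrm{ko}}
\newcommand{\ku}{\mathrm{ku}}
\newcommand{\MO}{\mathrm{MO}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\BO}{\mathrm{BO}}
\newcommand{\BSO}{\mathrm{BSO}}
\newcommand{\BSpin}{\mathrm{BSpin}}
\newcommand{\MSpin}{\mathrm{MSpin}}
\newcommand{\HZ}{\mathrm{H}\mathbb{Z}}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
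\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\title[Spin bordism rings and the spin${}^c$ orientation]{Spin bordism rings and a multiplicative section of the spin${}^c$ orientation of $\mathrm{K}$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a presentation of the spin bordism ring by generators and relations, and we determine the $2$-local spin${}^c$ bordism ring together with the involution that it inherits from Real spin bordism. In both cases, the products are expressed through explicit operators on a polynomial algebra over $\mathbb{F}_2$. We also show that the Atiyah--Bott--Shapiro orientation $\mathrm{MSpin}^c \to \mathrm{ku}$ has a $2$-local section which is a map of $E_1$-ring spectra. In particular, a $2$-local ring spectrum has a multiplicative spin${}^c$ orientation exactly when it receives a ring map from $\mathrm{ku}$.
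\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper determines the multiplication in spin and spin${}^c$ bordism, whose additive structure was found by Anderson, Brown, and Peterson \cite{ABP} in 1967. The first theorem refers to a polynomial $\FF$-algebra $N$, operators $q$ and $\Theta$ on $N$, and elements $z_k, X_k, Y_k, Y_{kl}, G_{klm} \in N$, all of which are defined below.

\begin{theorem}[Section \ref{sec.spin}]\label{thm.spin}
The spin bordism ring $\MSpin_*$ is the commutative ring with the generators listed in Figure \ref{figure.generators} and the following relations, where $k,l,m,n \geq 3$ are odd.
\begin{enumerate}
\item $2\eta = \eta^3 = \eta a = 0$ and $a^2 = 4b$.
\item $2e_k = \eta e_k = a e_k = \eta c_k = 0$, \ $b e_k = \eta^2 d_k$, \ $a c_k = 4 d_k$, and $a d_k = b c_k$.
\item $c_kc_l = 4y_{kl}$, \ $c_kd_l = a y_{kl}$, \ $d_kd_l = b y_{kl}$, \ $e_kc_l = 0$, \ $e_kd_l = \eta^2 y_{kl}$, and $e_ke_l = t(X_kz_l)$.
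\item $y_{kl} = y_{lk}$, \ $y_{kl}c_m = y_{km}c_l$, \ $y_{kl}d_m = y_{km}d_l$, and
\[
y_{kl}e_m - y_{km}e_l = t(G_{klm}), \qquad y_{kl}y_{mn} - y_{km}y_{ln} = t(G_{klm}z_n).
\]
\item The symbol $t(g)$ is additive in $g$ and is zero if $\Theta g = 0$. For every generator $x$, we have $x \cdot t(g) = t(\bar{x} g)$.
\end{enumerate}
\end{theorem}

\begin{figure}[h]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|c|c|c|c|}\hline
generator $x$ & indices & degree & $\KO$-part & unoriented class $\bar{x}$ \\ \hline
$\eta,\ a,\ b$ & & $1,\ 4,\ 8$ & $\eta,\ a,\ b$ & $0$ \\ \hline
$y_k$ & $k \geq 2$ even & $4k$ & $b^{k/2}u_k$ & $Y_k$ \\ \hline
$y_{kl}$ & $k,l \geq 3$ odd & $4k+4l$ & $b^{(k+l)/2}u_ku_l$ & $Y_{kl}$ \\ \hline
$c_k$ & $k \geq 3$ odd & $4k$ & $ab^{(k-1)/2}u_k$ & $0$ \\ \hline
$d_k$ & $k \geq 3$ odd & $4k+4$ & $b^{(k+1)/2}u_k$ & $0$ \\ \hline
$e_k$ & $k \geq 3$ odd & $4k-2$ & $\eta^2b^{(k-1)/2}u_k$ & $q(z_k)$ \\ \hline
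$t(g)$ & $g \in N$ & $|g|-6$ & $0$ & $\Theta g$ \\ \hline
\end{tabular}
\caption{Generators of $\MSpin_*$. The last two columns are their coordinates in the fiber product of Theorem \ref{thm.pullback}.}\label{figure.generators}
\end{figure}

Here is the algebra $N$. Let $\mathrm{AH}(x) = \exp(\sum_{j \geq 0} x^{2^j}/2^j)$ be the Artin--Hasse exponential, and put
\[
f(x) = \prod_{m \geq 1} \mathrm{AH}(\ell_m x^m), \qquad |\ell_m| = m.
\]
The substitution $f(x) \mapsto f(x+x^2)$ defines a ring endomorphism $\Sq = \sum_i \Sq^i$ of $\FF[\ell_1,\ell_2,\dots]$, where $\Sq^i$ lowers degree by $i$. It descends to
\[
\fN = \FF[\ell_1,\ell_2,\dots]/(\ell_1,\ell_3,\ell_7,\ell_{15},\dots),
\]
which we will identify with the unoriented bordism ring. Let $\alpha(m)$ be the number of ones in the binary expansion of $m$. Define subalgebras $N \subset N^c \subset \fN$ by
\[
\begin{aligned}
N &= \FF[\,\ell_m^4 \ (\alpha(m)=1),\ \ \ell_m^2 \ (\alpha(m)=2),\ \ \ell_m \ (\alpha(m) \geq 3)\,], \\
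N^c &= \FF[\,\ell_m^2 \ (\alpha(m) \leq 2),\ \ \ell_m \ (\alpha(m) \geq 3)\,],
\end{aligned}
\]
where the indices $m = 2^j-1$ are omitted. Put $q = \Sq^2\Sq^2$ and $\Theta = \Sq^2\Sq^2\Sq^2$. For odd $k,l,m \geq 3$, put
\begin{equation}\label{eq.defs}
\begin{gathered}
z_k = \ell_{4k+2}, \qquad X_k = \Sq^2 z_k, \qquad Y_{kl} = X_kX_l + q(z_kz_l), \\
G_{klm} = z_k(X_mz_l + X_lz_m) + \Sq^1(z_k)\,\Sq^1(z_lz_m).
\end{gathered}
\end{equation}
If $k$ is a power of $2$, then $Y_k = \ell_k^4$. The remaining $Y_k$ are given by the recursion in Proposition \ref{prop.Y}; the first is $Y_6 = \ell_{12}^2 + \ell_{11}\ell_{13} + \ell_5^2\ell_{14}$. Proposition \ref{prop.decomposition} lists elements that span the kernel of $\Theta$.

For spin${}^c$ bordism, the answer is shorter.

\begin{theorem}[Section \ref{sec.spinc}]\label{thm.spinc}
There is a ring isomorphism
\[
\MSpin^c_* \otimes \ZZ_{(2)} \cong \ZZ_{(2)}[\beta, y^c_1, y^c_2, \dots] \oplus q(N^c), \qquad |\beta| = 2, \quad |y^c_k| = 4k.
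\]
The second summand is the torsion ideal. Its elements multiply as they do in $N^c$, they are annihilated by $2$ and $\beta$, and $y^c_k$ acts on them as multiplication by $\ell_{2k}^2$. The involution induced by the Real spin bordism spectrum $\MSpin^c_{\RR}$ of \cite{HK} sends $\beta$ to $-\beta$, and fixes each $y^c_k$ and each torsion class.
\end{theorem}

Halladay and Kamel \cite{HK} showed that the standard orientations of $\mathrm{K}$-theory can all be recovered from the spin${}^c$ orientation, equipped with a Real structure. The Anderson--Brown--Peterson splitting gives this orientation an additive section at the prime $2$, and Abdallah and Kamel \cite{AK} made the splitting equivariant. We show that the underlying orientation has a multiplicative section.

\begin{theorem}[Section \ref{sec.section}]\label{thm.section}
After localization at $2$, the Atiyah--Bott--Shapiro orientation $\MSpin^c \to \ku$ has a section which is a map of $E_1$-ring spectra.
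\end{theorem}

\begin{corollary}
A $2$-local homotopy ring spectrum (respectively, $E_1$-ring spectrum) receives a ring map (respectively, an $E_1$-map) from $\MSpin^c$ if and only if it receives one from $\ku$. Every $2$-local $\MSpin^c$-module is functorially a $\ku$-module.
\end{corollary}

Thus, at the prime $2$, connective $\mathrm{K}$-theory is related to spin${}^c$ bordism as mod $2$ homology is to unoriented bordism and integral homology is to oriented bordism. The corresponding statement for $\MSpin \to \ko$ is false, by a theorem of Stolz \cite{Stolz94}.

\begin{remark}
The model for Theorems \ref{thm.spin} and \ref{thm.spinc} is Wall's presentation of the oriented bordism ring \cite{Wall}, whose torsion is the image of a derivation of a polynomial algebra. Several ingredients are known. Both rings were determined modulo torsion by Stong \cite[Chapter XI]{Stong}. The description of $H_*\MSpin$ by a polynomial algebra with an action of $\Sq^1$ and $\Sq^2$ is due to Giambalvo and Pengelley \cite{GP}; see also \cite{Stolz92}. The use of Witt coordinates on $H_*\BO$ follows \cite{Baker}. The closest earlier result on the full ring is that of Abdallah and Salch \cite{AS}, who computed the mod $2$ spin${}^c$ bordism ring in degrees at most $33$, and in all degrees up to uniform $F$-isomorphism. What we add is the construction of the invariants, the relations among them, and their gluing to the $\KO$-theoretic part. Products in spin${}^c$ bordism are also the source of the obstructions in \cite{HK} and \cite{AHK} to realizing $\MSpin$ as a fixed point spectrum.
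\end{remark}

\begin{remark}
Like Wall's presentation, ours is not minimal. We do not know whether the section in Theorem \ref{thm.section} can be made $E_2$ or $C_2$-equivariant. It cannot be made $E_\infty$ (Remark \ref{rem.sharp}).
\end{remark}

\subsection{Overview of the paper}
In Section \ref{sec.prelim}, we identify the images of spin and spin${}^c$ bordism in $\fN$ with rings of invariants in $N$ and $N^c$. In Section \ref{sec.invariants}, we compute these invariants. The main step is the construction of the classes $Y_k$ from a lift of Frobenius. Section \ref{sec.spinc} proves Theorem \ref{thm.spinc}. In Section \ref{sec.spin}, we express $\MSpin_*$ as a fiber product and deduce Theorem \ref{thm.spin}. In Section \ref{sec.section}, we obtain a periodic section from Snaith's theorem and lift it to a connective one. Some of the obstructions vanish by B\"okstedt's computation of $\mathrm{THH}(\ZZ)$, and the rest are detected in unoriented bordism, where they vanish too.

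\section{Preliminaries}\label{sec.prelim}

Homology has coefficients in $\FF$. We write $\cA$ for the Steenrod algebra and $\zeta_j \in \cA_*$ for the conjugates of the Milnor generators.

\subsection{Modules over $\cA(1)$ and $\cE(1)$}
We let $\Sq^1$ and $\Sq^2$ act on homology by the duals of their actions on cohomology. Put $Q_0 = \Sq^1$ and $Q_1 = \Sq^1\Sq^2 + \Sq^2\Sq^1$. The algebra $\cA(1)$ is generated by $\Sq^1$ and $\Sq^2$, and $\cE(1)$ is the exterior algebra on $Q_0$ and $Q_1$. Their top classes are $\Theta$ and $q = Q_0Q_1$, respectively, and $Q_1$ is central in $\cA(1)$. On the algebras below, $Q_0$ and $Q_1$ are derivations, and
\[
\Sq^2(vw) = \Sq^2(v)w + Q_0(v)Q_0(w) + v\,\Sq^2(w).
\]
In particular, $\Sq^2(w^2) = (Q_0w)^2$. A \textit{cycle} is an element killed by $Q_0$ and $Q_1$, and an \textit{invariant} is an element killed by $\Sq^1$ and $\Sq^2$. We write $M^{\cE(1)}$ and $M^{\cA(1)}$ for the cycles and the invariants of $M$.

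The \textit{joker} is the $\cA(1)$-module with one generator $z$ and the relation $\Sq^1\Sq^2z = 0$. It has basis $z, Q_0z, \Sq^2z, Q_1z, q(z)$. Its homology with respect to either $Q_i$ is spanned by $\Sq^2z$, and its only nonzero invariant is $q(z)$.

\begin{proposition}[\cite{AM}, \cite{Margolis}]\label{prop.AM}
Let $M \to M'$ be a map of nonnegatively graded $\cA(1)$-modules or $\cE(1)$-modules of finite type which induces isomorphisms on $Q_0$-homology and $Q_1$-homology. If $M$ has no free summand, then the map is a split injection with free cokernel.
\end{proposition}

\subsection{The Anderson--Brown--Peterson splittings}
For a partition $J$ with sum $|J|$, let $\pi^J$ be the corresponding product of $\KO$-Pontrjagin classes \cite{ABPsu}. Put $n_J = 4|J|$ if $|J|$ is even, and $n_J = 4|J|-2$ if $|J|$ is odd.

\begin{theorem}[\cite{ABP}, \cite{Stong}]\label{thm.ABP}
The map $\MSpin \to \KO$ defined by $\pi^J$ lifts to the connective cover $\ko\langle n_J\rangle$. These lifts, their complex analogues, and suitable mod $2$ cohomology classes give $2$-local equivalences
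\[
\MSpin \simeq \bigvee_{1 \notin J} \ko\langle n_J \rangle \vee \mathrm{H}T, \qquad
\MSpin^c \simeq \bigvee_{J} \Sigma^{4|J|}\ku \vee \mathrm{H}T^c,
\]
where $T$ and $T^c$ are graded $\FF$-vector spaces. Neither bordism ring has odd torsion, and $\MSpin_*[1/2]$ is polynomial on one generator in each degree $4k > 0$.
\end{theorem}

The cohomology of each indecomposable summand is a cyclic $\cA$-module. Hence the mod $2$ Hurewicz map of a summand is nonzero only in its bottom degree, and the Hurewicz maps of $\MSpin$ and $\MSpin^c$ surject onto the comodule primitives. Both Adams spectral sequences collapse.

\subsection{Witt coordinates}
Identify $f(x)$ with the generating series of the images of the generators of $H_m\mathbb{RP}^\infty$ in $H_*\BO$. Then $H_*\BO = \FF[\ell_1,\ell_2,\dots]$, and the operators $\Sq^i$ of the introduction are the duals of the Steenrod squares. For odd $n$, the elements $\ell_n,\ell_{2n},\ell_{4n},\dots$ generate a sub-Hopf algebra which represents the $2$-typical Witt vectors. In particular, $\ell_n$ is primitive.

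It is convenient to compute in $\ZZ_{(2)}[\ell_1,\ell_2,\dots]$ and its rationalization, where
\begin{equation}\label{eq.log}
\log f(x) = \sum_m L_mx^m, \qquad L_m = \sum_{2^j \mid m} 2^{-j}\ell_{m/2^j}^{2^j}, \qquad \Sq^iL_m = \binom{m-i}{i}L_{m-i}.
\end{equation}
For $i = 0,1$, put $d = 2^{i+1}-1$. Then $Q_i$ is the reduction of the integral derivation $D_d$ defined by $f(x) \mapsto x^{d+1}f'(x)$, which satisfies $D_dL_m = (m-d)L_{m-d}$. Let $p_m$ be the reduction of $mL_m$. Thus $p_m = \ell_m$ for odd $m$, $p_{2m} = p_m^2$, and $p_m = 0$ for $m \leq 0$. We obtain
\begin{equation}\label{eq.Q}
Q_i\ell_m = p_{m-d} + \sum_{j \geq 1,\ 2^j \mid m} \ell_{m/2^j}^{2^j-1}\,Q_i\ell_{m/2^j}.
\end{equation}

The homology groups of $\BSpin$, $\BSpin^c$, and $\BSO$ inject into $H_*\BO$. Their images are the polynomial algebras on the classes $\ell_m^{2^{\epsilon(m)}}$, where $\epsilon(m)$ is given by
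\begin{center}
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{c|ccc}
 & $\alpha(m)=1$ & $\alpha(m)=2$ & $\alpha(m) \geq 3$ \\ \hline
$\BSpin$ & $2$ & $1$ & $0$ \\
$\BSpin^c$ & $1$ & $1$ & $0$ \\
$\BSO$ & $1$ & $0$ & $0$
\end{tabular}
\end{center}
(compare \cite{Baker}). Indeed, the Dieudonn\'e module \cite{Schoeller} of $H_*\BO$ is cyclic in each degree, so a sub-Hopf algebra is determined by its Poincar\'e series. The algebras in the table are sub-Hopf algebras. Their Poincar\'e series agree with those of the three cohomology rings, which are quotients of $H^*\BO$ and are polynomial with generators in the following degrees $i \geq 2$: those with $i \neq 2^j+1$ for $j \geq 0$, those with $i \neq 2^j+1$ for $j \geq 1$, and all of them, respectively \cite{Stong}.

The double loop map $\Omega^2S^3 \to \BO$ which is nontrivial on $\pi_1$ has Thom spectrum $\mathrm{H}\FF$ \cite{Mahowald}. It gives an injection of comodule algebras $\cA_* \to H_*\MO$. The classes $\zeta_j$ correspond to the primitive generators of $H_*\Omega^2S^3$ \cite[Theorem III.2.2]{BMMS}, so $\zeta_j \mapsto \ell_{2^j-1}$ under the Thom isomorphism. It follows that the $\Sq^i$ descend to $\fN$. The images in $\fN$ of the homology of $\BSpin$ and $\BSpin^c$ are $N$ and $N^c$. We denote the image of $H_*\BSO$ by $W$. Note that $N \subset N^c \subset W$, and that $w^2 \in N$ if and only if $w \in W$.

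\begin{proposition}\label{prop.Hurewicz}
The Hurewicz map and the Thom isomorphism induce a ring isomorphism $\MO_* \cong \fN$. It identifies the image of $\MSpin_*$ with $N^{\cA(1)}$, and the image of $\MSpin^c_*$ with $(N^c)^{\cE(1)}$. Moreover,
\[
H_*\MSpin \cong \cA_* \mathbin{\square}_{\cA(1)_*} N \qquad \text{and} \qquad H_*\MSpin^c \cong \cA_* \mathbin{\square}_{\cE(1)_*} N^c.
\]
\end{proposition}
\begin{proof}
We use the following form of the fundamental theorem of relative Hopf modules (\cite{Takeuchi}; see also \cite[Section 5]{Stolz92}). Let $C$ be a quotient Hopf algebra of $\cA_*$, and let $B = \cA_* \mathbin{\square}_C \FF$. If $B \to H$ is a map of connected commutative $\cA_*$-comodule algebras, then $H \cong \cA_* \mathbin{\square}_C (\FF \otimes_B H)$. In particular, the $\cA_*$-primitives of $H$ map isomorphically to the $C$-primitives of $\FF \otimes_B H$.

By the table, the map $\cA_* \to H_*\MO$ restricts to maps
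\[
\FF[\zeta_1^4,\zeta_2^2,\zeta_3,\dots] \to H_*\MSpin \qquad \text{and} \qquad \FF[\zeta_1^2,\zeta_2^2,\zeta_3,\dots] \to H_*\MSpin^c.
\]
Apply the theorem to these three maps, with $C = \FF$, $\cA(1)_*$, and $\cE(1)_*$. The quotients $\FF \otimes_B H$ are $\fN$, $N$, and $N^c$. In each case, the Thom isomorphism is a map of $C$-comodules, and the Hurewicz map surjects onto the primitives.
\end{proof}

\section{The invariants of $N$ and $N^c$}\label{sec.invariants}

In this section, we split $N$ and $N^c$ into explicit summands and a free module. We then record the relations among the invariants of $N$.

\subsection{Margolis homology}
Let $\pi \colon \fN \to \FF[\ell_2,\ell_4,\ell_6,\dots]$ be the quotient by the generators of odd degree. By \eqref{eq.Q}, $\pi$ kills the images of $Q_0$ and $Q_1$. Define
\[
P^c = \FF[\,\ell_{2k}^2 : k \geq 1\,], \qquad P = \FF[\,\ell_k^4 \ (k = 2^j \geq 2),\ \ \ell_{2k}^2 \ (k \neq 2^j)\,].
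\]
The algebra $P$ has one generator in each degree $4k \geq 8$.

\begin{lemma}\label{lem.Margolis}
For $i = 0,1$, the map $\pi$ induces isomorphisms $H(N;Q_i) \cong P$ and $H(N^c;Q_i) \cong P^c$.
\end{lemma}
\begin{proof}
The odd generators of $N$ and $N^c$ are the $\ell_n$ with $n$ odd and not of the form $2^j \pm 1$. Let $m$ be even with $\alpha(m) \geq 3$. Then $\ell_{m-d}$ is one of these generators, and $Q_i\ell_m \equiv \ell_{m-d}$ modulo decomposables. We may therefore replace $\ell_{m-d}$ by $Q_i\ell_m$ in the list of generators.

The odd generators which are not replaced are those with $\alpha(n+d) \leq 2$. For both $d=1$ and $d=3$, these indices are exactly the numbers
\[
n(r,j) = 2^j(2^r+1+d) - d, \qquad r \geq 2, \quad j \geq 1.
\]
Extend this formula to $j = 0$, so that $n(r,0) = 2^r+1$. Since $n(r,j+1) - d = 2n(r,j)$, equation \eqref{eq.Q} gives $Q_i\ell_{n(r,j+1)} = \ell_{n(r,j)}^2$. So, as an algebra with the differential $Q_i$, each of $N$ and $N^c$ is a tensor product of factors of three kinds:
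\begin{enumerate}
\item $\FF[\ell_m, Q_i\ell_m]$, for even $m$ with $\alpha(m) \geq 3$;
\item $\FF[\ell_{n(r,0)}^2, \ell_{n(r,1)}, \ell_{n(r,2)}, \dots]$, for $r \geq 2$;
\item $\FF[\ell_m^{2^{\epsilon(m)}}]$ with zero differential, for even $m$ with $\alpha(m) \leq 2$.
\end{enumerate}
The homology of (1) is $\FF[\ell_m^2]$. The algebra (2) is the Koszul complex of the sequence of generators of $\FF[\ell_{n(r,0)}^2, \ell_{n(r,1)}^2, \dots]$, so its homology is $\FF$. The K\"unneth theorem finishes the proof.
\end{proof}

\begin{corollary}\label{cor.E1}
As $\cE(1)$-modules, $N$ and $N^c$ are the direct sums of free modules with the trivial modules $P$ and $P^c$, respectively. In particular, a cycle killed by $\pi$ lies in the image of $q$, and $(N^c)^{\cE(1)} = P^c \oplus q(N^c)$.
\end{corollary}
\begin{proof}
The subalgebras $P \subset N$ and $P^c \subset N^c$ consist of squares, hence of cycles. Apply Lemma \ref{lem.Margolis} and Proposition \ref{prop.AM}.
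\end{proof}

The same change of generators shows that $W$ is polynomial on the classes $\ell_{2^j}^2$ with $j \geq 1$, together with the pairs $\ell_m, Q_0\ell_m$ for even $m$ which are not powers of $2$. Define a linear map $h \colon W \to W$ on monomials in these generators as follows. Find the least $m$ for which the factor $\ell_m^i(Q_0\ell_m)^j$ is not an even power of $\ell_m$. If $i$ is even, replace that factor by $\ell_m^{i+1}(Q_0\ell_m)^{j-1}$. If $i$ is odd, or there is no such $m$, send the monomial to zero. Then $Q_0h + hQ_0$ is the identity in odd degrees.

\subsection{Lifting the generators}
The generators of $P$ of degree $8j+4$ come from jokers.

\begin{lemma}\label{lem.joker}
For odd $k \geq 3$, we have $z_k \in N$ and $X_k = x_k^2$, where $x_k = \ell_{2k} + \frac{k+1}{2}\ell_k^2 \in W$. Thus $z_k$ generates a quotient of the joker.
\end{lemma}
\begin{proof}
Put $n = 2k+1$. Then $n \equiv 3 \pmod 4$ and $\alpha(n) \geq 3$, so $z_k = \ell_{2n} \in N$. By \eqref{eq.log}, we have $\ell_{2n} = L_{2n} - \ell_n^2/2$, the element $\Sq^2\ell_n = \binom{n-2}{2}\ell_{n-2}$ is divisible by $2$, and
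\[
\Sq^1\ell_n = k(2\ell_{2k} + \ell_k^2), \qquad \Sq^2L_{2n} = k(4k-1)\bigl(2\ell_{4k} + \ell_{2k}^2 + \tfrac12\ell_k^4\bigr).
\]
Therefore
\[
\Sq^2\ell_{2n} = \Sq^2L_{2n} - \ell_n\Sq^2\ell_n - \tfrac12(\Sq^1\ell_n)^2 \equiv \ell_{2k}^2 + \tfrac{k(3k-1)}{2}\,\ell_k^4 \pmod 2,
\]
and $k(3k-1)/2 \equiv (k+1)/2 \pmod 2$.
\end{proof}

For the other generators, we use the lift of Frobenius $\varphi$ on $\ZZ_{(2)}[\ell_1,\ell_2,\dots]$ defined by $(\varphi f)(x^2) = f(x)f(-x)$. Equivalently, $\varphi(L_m) = 2L_{2m}$. Given $z \in N$, let $\tilde{z}$ be its lift with coefficients $0$ and $1$, and let $\delta(z) \in \fN$ be the reduction of $(\varphi(\tilde z) - \tilde z^2)/2$. Put
\[
\gamma(z) = Q_0(z\,Q_1z) = Q_0z \cdot Q_1z + z\,q(z).
\]

\begin{lemma}\label{lem.delta}
For $z \in N$, we have $\delta(z) \in N$, and $q(\delta z) + \gamma(z) = v^2$ for some $v \in W$. If $z \equiv \ell_m$ modulo decomposables of $\fN$, then $\delta(z) \equiv \ell_{2m}$.
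\end{lemma}
\begin{proof}
On the integral polynomial ring, the operation $\delta = (\varphi - (\;)^2)/2$ satisfies
\[
\delta(w+w') \equiv \delta w + \delta w' + ww', \qquad \delta(ww') \equiv w^2\,\delta w' + w'^2\,\delta w \pmod 2.
\]
In particular, $\delta(w^2) \equiv 0$. Also, $\delta(\ell_m)$ is congruent to $\ell_{2m}$ modulo decomposables, and it involves only those $\ell_{m'}$ for which $m'/m$ is an integral power of $2$, so that $\alpha(m') = \alpha(m)$. This proves the first and last claims.

The forms $dL_m$ are a basis for the differentials of $\ZZ_{(2)}[\ell_1,\ell_2,\dots]$, so $d\tilde z = \sum g_m\,dL_m$ with $g_m$ integral. Then $\frac12 D_3\varphi(\tilde z) = \sum \varphi(g_m)D_3L_{2m}$, which gives
\[
Q_1\delta(z) + z\,Q_1z = \sum_m g_m^2\,p_{2m-3}.
\]
Applying $Q_0$ yields $q(\delta z) + \gamma(z) = (\sum g_mp_{m-2})^2$. This square lies in $N$, so its square root lies in $W$.
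\end{proof}

Put $Y_k = 0$ for odd $k \geq 3$.

\begin{proposition}\label{prop.Y}
Starting from the odd $k \geq 3$, the formulas
\[
\begin{aligned}
z_{2k} &= \Sq^2\delta(z_k) + Y_kz_k, \\
Y_{2k} &= h(Q_1z_k + x_kQ_0x_k)^2 + \gamma(z_k) + Y_k\,\Sq^2z_k, \\
x_{2k}^2 &= Y_{2k} + \Sq^2z_{2k}
\end{aligned}
\]
define elements $z_k \in N$, $Y_k \in N$, and $x_k \in W$ for every $k$ which is not a power of $2$. Each $Y_k$ is invariant. For even $k$, we have $\pi(Y_k) \equiv \ell_{2k}^2$ modulo decomposables of $P$.
\end{proposition}
\begin{proof}
We prove by induction that the elements are defined, that $Y_k = x_k^2 + \Sq^2z_k$ is invariant, and that $z_k \equiv \ell_{4k+2}$ modulo decomposables of $\fN$. For odd $k$, this is Lemma \ref{lem.joker}. Assume it for $k$, and write $z = z_k$, $x = x_k$, $Y = Y_k$, and $s = \Sq^2z = x^2 + Y$. Then $s$ is a cycle, and
\[
q(z) = \Sq^2s = (Q_0x)^2.
\]
Hence $Q_1z + xQ_0x$ is an element of $W$ of odd degree which is killed by $Q_0$. So $w = h(Q_1z + xQ_0x)$ satisfies $Q_0w = Q_1z + xQ_0x$.

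The element $Y_{2k} = w^2 + \gamma(z) + Ys$ is killed by $Q_0$, because each of its terms is. Since $s$ is a cycle, we have $\Sq^2Q_0z = Q_1z$, $\Sq^2Q_1z = 0$, and $\Theta z = 0$. The Cartan formula then gives $\Sq^2\gamma(z) = (Q_1z)^2 + s\,q(z)$. Therefore
\[
\Sq^2Y_{2k} = (Q_1z)^2 + x^2q(z) + (Q_1z)^2 + s\,q(z) + Yq(z) = 0.
\]
By Lemma \ref{lem.delta}, $\Sq^2z_{2k} = \gamma(z) + v^2 + Ys$ with $v \in W$, so we can take $x_{2k} = w + v$. Modulo decomposables, we have
\[
z_{2k} \equiv \Sq^2\ell_{8k+4} \equiv \binom{8k+2}{2}\ell_{8k+2} = \ell_{8k+2}.
\]
This completes the induction.

Finally, $Q_0w \equiv \ell_{4k-1}$ is indecomposable in $\fN$, so $w \equiv \ell_{4k}$ modulo decomposables of $W$. The map $\pi$ kills $\gamma(z)$, and it sends both $Ys$ and the square of a decomposable element of $W$ to decomposables of $P$. So $\pi(Y_{2k}) \equiv \ell_{4k}^2$.
\end{proof}

When $k \geq 2$ is a power of $2$, the element $Y_k = \ell_k^4$ is also invariant. Put $\bar y_k = \pi(Y_k)$ for even $k$, and $\bar y_k = \pi(X_k)$ for odd $k$. We have shown that
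\[
P = \FF[\bar y_2, \bar y_3, \bar y_4, \dots].
\]
Give $\bar y_k$ weight $k$, and write $P = P^{\mathrm{ev}} \oplus P^{\mathrm{odd}}$ according to the parity of the weight.

\subsection{Relations}

\begin{proposition}\label{prop.relations}
For odd $k,l,m,n \geq 3$, the element $Y_{kl}$ is invariant, $\pi(Y_{kl}) = \bar y_k\bar y_l$, and
\[
\begin{aligned}
q(z_k)\,q(z_l) &= \Theta(X_kz_l), \\
Y_{kl}\,q(z_m) + Y_{km}\,q(z_l) &= \Theta(G_{klm}), \\
Y_{kl}Y_{mn} + Y_{km}Y_{ln} &= \Theta(G_{klm}z_n).
\end{aligned}
\]
\end{proposition}
\begin{proof}
The operator $q$ is linear over the cycles and kills the image of $Q_0$. Hence
\begin{equation}\label{eq.Theta}
\Theta(g z_n) = q\bigl(\Sq^2(g)\,z_n\bigr) + q(g)X_n \qquad \text{for all } g \in N.
\end{equation}
Taking $g = z_k$ shows that $\Theta(z_kz_l) = X_kq(z_l) + q(z_k)X_l = \Sq^2(X_kX_l)$. Since $Y_{kl}$ is a cycle, it is invariant. Taking $g = X_k$ gives the first identity.

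For the other two, we claim that
\begin{equation}\label{eq.G}
\Sq^2G_{klm} = Y_{kl}z_m + Y_{km}z_l.
\end{equation}
Write $z' = Q_0z$ and $z'' = Q_1z$. Applying $\Sq^2$ to the two terms of $G_{klm}$ in \eqref{eq.defs} gives
\begin{gather*}
X_k(X_mz_l + X_lz_m) + z_k'(X_mz_l' + X_lz_m') + z_k\bigl(q(z_m)z_l + q(z_l)z_m\bigr), \\
z_k''(z_l'z_m + z_lz_m') + z_k'(z_l''z_m + z_lz_m'') + z_k'(X_mz_l' + X_lz_m').
\end{gather*}
Their sum is the right side of \eqref{eq.G}, because $q(z_kz_l) = q(z_k)z_l + z_k''z_l' + z_k'z_l'' + z_kq(z_l)$. Applying $q$ to \eqref{eq.G} gives the second identity. Applying $\Sq^2$ gives $q(G_{klm}) = Y_{kl}X_m + Y_{km}X_l$, and the third identity then follows from \eqref{eq.Theta} with $g = G_{klm}$.
\end{proof}

For each monomial $\mu$ in the $\bar y_k$, pair off the factors with odd index in some way, leaving one over if $\mu$ has odd weight. Let $g_\mu \in N$ be obtained from $\mu$ by replacing each $\bar y_k$ of even index by $Y_k$, each pair $\bar y_k\bar y_l$ by $Y_{kl}$, and the leftover factor $\bar y_k$ by $z_k$.

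\begin{proposition}\label{prop.decomposition}
The element $g_\mu$ generates a trivial $\cA(1)$-module if $\mu$ has even weight, and a joker if $\mu$ has odd weight. The module $N$ is the direct sum of these submodules and a free module. Consequently:
\begin{enumerate}
\item The kernel of $\Theta$ is spanned by $\Sq^1N$, $\Sq^2N$, and the $g_\mu$.
\item The ring $H = N^{\cA(1)}/\Theta N$ is concentrated in degrees $8j$ and $8j+2$. The map $\pi$ is a ring isomorphism $H_{8*} \cong P^{\mathrm{ev}}$. The rule $\pi(v) \mapsto \Sq^2v$, for cycles $v$, is an isomorphism of $P^{\mathrm{ev}}$-modules $P^{\mathrm{odd}} \cong H_{8*+2}$.
\end{enumerate}
\end{proposition}
\begin{proof}
The $g_\mu$ define a map to $N$ from a direct sum of trivial modules and jokers. By Lemma \ref{lem.Margolis}, it is an isomorphism on $Q_0$-homology and $Q_1$-homology, so Proposition \ref{prop.AM} gives the decomposition. Statement (1) follows. It also follows that $H$ has a basis consisting of the $g_\mu$ of even weight and the $q(g_\mu)$ of odd weight.

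If $v$ is a cycle, then $\Sq^2v$ is invariant. If in addition $\pi(v) = 0$, then $v \in q(N)$ by Corollary \ref{cor.E1}, so $\Sq^2v \in \Theta N$. Thus the rule in (2) is well defined, and it is linear over the invariants of degree $8j$. It takes $\mu = \pi(\Sq^2g_\mu)$ to $q(g_\mu)$.
\end{proof}

\begin{remark}
Let $k$ be even and not a power of $2$. If $Y_k$ were a square $w^2$, then $w \in W$ would be killed by $Q_0$ and congruent to $\ell_{2k}$ modulo decomposables. This is impossible, since $Q_0\ell_{2k} \equiv \ell_{2k-1}$. So $Y_k$ is an explicit spin class in $\MO_{4k}$ which is not a square. Milnor \cite{Milnor} asked for such a class in dimension $24$, and an explicit one in that dimension is given in \cite{AS}.
\end{remark}

\section{The spin${}^c$ bordism ring}\label{sec.spinc}

We begin by locating the Eilenberg--Mac Lane summands of Theorem \ref{thm.ABP}.

\begin{lemma}\label{lem.torsion}
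The forgetful maps to $\MO_* \cong \fN$ restrict to isomorphisms $T \cong \Theta N$ and $T^c \cong q(N^c)$.
\end{lemma}
\begin{proof}
The Hurewicz map is injective on $T$. A summand $\Sigma^n\mathrm{H}\FF$ gives a comodule map $\Sigma^n\cA_* \to H_*\MSpin$, and hence an $\cA(1)$-linear map $\Sigma^n\cA_* \to N$. Since $\cA_*$ is free over $\cA(1)$, the class $1 \in \cA_*$ lies in the image of $\Theta$. So $T$ injects into $\Theta N$.

By Theorem \ref{thm.ABP}, the quotient $N^{\cA(1)}/T$ has one basis element in degree $n_J$ for each partition $J$ with $1 \notin J$. By Proposition \ref{prop.decomposition}, so does $N^{\cA(1)}/\Theta N$. Hence $T \cong \Theta N$. The same argument applies to $T^c$, using Corollary \ref{cor.E1}.
\end{proof}

\subsection{Proof of Theorem \ref{thm.spinc}}
Localize at $2$. By Proposition \ref{prop.Hurewicz} and Corollary \ref{cor.E1}, the Adams spectral sequence for $\MSpin^c$ has
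\[
E_\infty = E_2 = \bigl(\FF[v_0,v_1] \otimes P^c\bigr) \oplus q(N^c).
\]
Here $v_0$ detects $2$, and $v_1$ detects the generator $\beta = [\CP^1]$ of $\MSpin^c_2 \cong \ZZ_{(2)}$. Every square in $\MO_*$ is represented by a stably complex manifold \cite{Milnor}, so we can choose $y^c_k$ in the image of $\MU_{4k}$ with unoriented class $\ell_{2k}^2$. The monomials in $2$, $\beta$, and the $y_k^c$, together with a basis of $T^c$, are detected by a basis of $E_\infty$. The groups are finitely generated in each degree, so
\[
\ZZ_{(2)}[\beta, y^c_1, y^c_2, \dots] \oplus T^c \to \MSpin^c_*
\]
is surjective. By Theorem \ref{thm.ABP}, the two sides have the same rank and the same torsion subgroup $T^c$, so the map is bijective.

A product with a torsion class is torsion, so by Lemma \ref{lem.torsion} it can be computed in $\fN$. There, $2$ and $\beta$ vanish, and $y_k^c$ becomes $\ell_{2k}^2$. This determines the ring.

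The involution of $\MSpin^c$ is compatible with complex conjugation on $\MU$, by the map $\MU_{\RR} \to \MSpin^c_{\RR}$ of \cite[Theorem 1.1]{HK}. Conjugation acts on $\MU_{2n}$ by $(-1)^n$, so it negates $\beta$ and fixes $y_k^c$. The involution of $\mathrm{Spin}^c(n)$ covers the identity of $\mathrm{SO}(n)$, so unoriented classes are preserved, and $T^c$ is fixed. This proves Theorem \ref{thm.spinc}.

\section{The spin bordism ring}\label{sec.spin}

In this section, we work integrally. Write
\[
\KO_* = \ZZ[\eta,a,b^{\pm1}]/(2\eta,\ \eta^3,\ \eta a,\ a^2-4b),
\]
and let $u_2,u_3,\dots$ be variables of degree $0$. For a partition $J$ with $1 \notin J$, let $u^J$ and $\bar y^J$ be the corresponding monomials.

\begin{definition}
Let $K \subset \KO_*[u_2,u_3,\dots]$ be spanned by the elements $x\,u^J$ with $|x| \geq n_J$. Let $\lambda \colon K \to H$ send $x\,u^J$ to zero if $|x| > n_J$, and to the element corresponding to $\bar y^J$ under Proposition \ref{prop.decomposition} if $x$ generates $\KO_{n_J}$.
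\end{definition}

The group $K$ is a subring, because $\eta^2 \cdot \eta^2 = 0$.

\begin{theorem}\label{thm.pullback}
The map $\lambda$ is a ring homomorphism, and there is a ring isomorphism
\[
\MSpin_* \cong K \times_H N^{\cA(1)},
\]
whose second coordinate is the underlying unoriented bordism class.
\end{theorem}

\subsection{$\KO$-characteristic numbers}
The total $\KO$-Pontrjagin class is multiplicative. So the $\KO$-characteristic numbers define a ring homomorphism
\[
\kappa \colon \MSpin_* \to \KO_* \otimes \Gamma,
\]
where $\Gamma$ is the graded dual of the Hopf algebra $\ZZ[\pi^1,\pi^2,\dots]$. The ring $\Gamma$ is polynomial, and we grade it by giving $\pi^j$ weight $j$. We call the functionals $\pi^J \colon \Gamma \to \ZZ$ with $1 \notin J$ the \textit{coordinates}.

When $\KO_n \neq 0$, put $j(n) = \lfloor (n+2)/4 \rfloor$, so that $n_J \leq n$ if and only if $|J| \leq j(n)$. There are no essential maps $\Sigma^n\mathrm{H}\FF \to \KO$. Hence Theorem \ref{thm.ABP} has the following consequences. The kernel of $\kappa$ is $T$. The group $\kappa(\MSpin_n)$ lies in weights at most $j(n)$. The coordinates map it $2$-locally isomorphically onto $\bigoplus_{|J| \leq j(n)} \KO_n$.

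Define $F_j \subset \Gamma$ by $\kappa(\MSpin_{4j}) = \KO_{4j} \otimes F_j$. The coordinates split the inclusion $F_j \subset \Gamma$ at $2$, so $\Gamma/F_j$ has no $2$-torsion. Since $\KO_{4i} \cdot \KO_{4j}$ has index $1$ or $4$ in $\KO_{4i+4j}$, it follows that $F_iF_j \subset F_{i+j}$. Let $F$ be the graded ring $\bigoplus_j F_j$.

The group $\MSpin_4$ is generated by a K3 surface. It has $\hat A$-genus $2$, and the index of its Dirac operator twisted by $\pi^1$ is $-48$. So $F_1$ is generated by an element $\rho$ which is congruent to $1$ modulo $2\Gamma$.

\begin{lemma}\label{lem.image}
For each $n \geq 0$ with $\KO_n \neq 0$, we have $\kappa(\MSpin_n) = \KO_n \otimes F_{j(n)}$.
\end{lemma}
\begin{proof}
For $n = 4j$, this is the definition. For $n = 8i+1$, the subgroup $\eta\,\kappa(\MSpin_{8i})$ already attains all possible coordinates.

For $n = 8i+2$, define $F'_i \subset \Gamma/2$ by $\kappa(\MSpin_{8i+2}) = \eta^2b^i \otimes F'_i$. The image of $\kappa$ contains $b \otimes \rho^2$, so $F'_i \subset F'_{i+1}$. It also contains $\eta^2b^{i+1} \otimes \rho F_{2i+1}$, so $F_{2i+1}/2 \subset F'_{i+1}$. The coordinates are injective on $F'_{i+1}$, and they take the same set of values on the two subspaces $F'_i$ and $F_{2i+1}/2$. So these subspaces are equal.
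\end{proof}

By Lemma \ref{lem.torsion}, the forgetful map induces a surjective ring homomorphism
\[
\bar\lambda \colon \kappa(\MSpin_*) \cong \MSpin_*/T \to H.
\]
By the description of the Hurewicz map following Theorem \ref{thm.ABP}, an element of degree $n = 8i$ or $8i+2$ is killed by $\bar\lambda$ exactly when its coordinates of weight $j(n)$ are even. Since $\rho \equiv 1$, the elements of $F_j$ whose coordinates of weight $j$ are even form the subgroup $2F_j + \rho F_{j-1}$. Put $\bar F = F/(2,\rho)$. By Lemma \ref{lem.image} and Proposition \ref{prop.decomposition}, $\bar\lambda$ gives a ring isomorphism $\bar F^{\mathrm{ev}} \cong P^{\mathrm{ev}}$ and a compatible module isomorphism $\bar F^{\mathrm{odd}} \cong P^{\mathrm{odd}}$.

\begin{lemma}\label{lem.F}
These maps form a ring isomorphism $\bar F \cong P$. Moreover, $F = \ZZ[\rho,\tilde y_2,\tilde y_3,\dots]$, where $\tilde y_k \in F_k$ reduces to $\bar y_k$.
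\end{lemma}
\begin{proof}
Sending an element of $F_j$ to its component of weight $j$ embeds the ring $\bar F$ in $\Gamma/2$. So $\bar F$ is a domain. Its product gives a nonzero $P^{\mathrm{ev}}$-bilinear pairing $* \colon P^{\mathrm{odd}} \times P^{\mathrm{odd}} \to P^{\mathrm{ev}}$ which preserves weight. For $p,p',r,r' \in P^{\mathrm{odd}}$, bilinearity gives
\[
rr'\,(p * p') = pr'\,(r * p') = pp'\,(r * r').
\]
Hence $p * p' = \nu\,pp'$ for a fixed nonzero $\nu$ of weight zero in the fraction field of $P$. Both $\nu\bar y_3^2$ and $\nu\bar y_5^2$ lie in $P$, so $\nu \in P$, and therefore $\nu = 1$.

By Nakayama's lemma, $F \otimes \ZZ_{(2)}$ has one generator in each positive weight. The rank of $F_j$ is the number of partitions of $j$, so these generators are algebraically independent. The ring $F[1/2] \cong \MSpin_*[1/2]$ is also polynomial with one generator in each positive weight. So the indecomposables of $F$ are infinite cyclic in each positive weight, and $F$ is polynomial. We can adjust its generators by decomposables so that they reduce to the $\bar y_k$.
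\end{proof}

The polynomiality of $F$ recovers Stong's description of $\MSpin_*$ modulo torsion \cite{Stong}.

\begin{proof}[Proof of Theorem \ref{thm.pullback}]
Send $x\,u^J \in K_n$ to $x \otimes \rho^{\,j(n)-|J|}\,\tilde y^J$. By Lemmas \ref{lem.image} and \ref{lem.F}, this is an additive isomorphism $K \cong \kappa(\MSpin_*)$. It is multiplicative. Indeed, $j(n)$ is additive on multiples of $4$, and in all other degrees the coefficients have order $2$, while $\rho \equiv 1 \pmod 2$. By construction, it takes $\lambda$ to $\bar\lambda$.

We now have a commutative square of surjective ring homomorphisms from $\MSpin_* \to K$ to $N^{\cA(1)} \to H$. By Lemma \ref{lem.torsion}, it induces an isomorphism $T \cong \Theta N$ on kernels, so it is a pullback.
\end{proof}

\subsection{Proof of Theorem \ref{thm.spin}}
Let $\Omega$ be the ring defined by the presentation. Each row of Figure \ref{figure.generators} gives elements of $K \times_H N^{\cA(1)}$. These satisfy the relations. In the first coordinate, this is immediate from the relations in $\KO_*$. In the second, it follows from Proposition \ref{prop.relations} and the linearity of $\Theta$ over the invariants. We obtain a homomorphism $\Omega \to \MSpin_*$.

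By (5), the elements $t(g)$ form an ideal $I \subset \Omega$ which maps isomorphically onto $T \cong \Theta N$. It remains to show that $\Omega/I \to K$ is an isomorphism.

By (1), $\Omega/I$ is an algebra over $\ko_*$. By (3), it is spanned over $\ko_*$ by the monomials in the $y_k$ and $y_{kl}$, together with the products of such monomials with a single $c_m$, $d_m$, or $e_m$. By (4), such a product depends only on the partition $J$ formed by all of its indices and on which of the letters $c,d,e$ occurs.

If $|J|$ is even, we get a cyclic $\ko_*$-module, which maps onto the free module $\KO_{\geq n_J} \cdot u^J$. This map is therefore bijective. If $|J|$ is odd, we get a module with three generators $c,d,e$. By (2), it is additively generated by
\[
e, \qquad b^ic, \qquad b^id, \qquad \eta b^id, \qquad \eta^2b^id \qquad (i \geq 0),
\]
and $2e = 0$. These elements map to the generators of the successive nonzero groups of $\KO_{\geq n_J} \cdot u^J$, which have the same orders. Since $K$ is the direct sum of the modules $\KO_{\geq n_J} \cdot u^J$, the map $\Omega/I \to K$ is an isomorphism. This proves Theorem \ref{thm.spin}.

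\begin{example}
The class $e_3$ of degree $10$ has unoriented class $\ell_5^2$. Its square is $t(X_3z_3)$, which is nonzero and has vanishing $\KO$-characteristic numbers. In degree $22$, the class $t(\ell_{28})$ has unoriented class $(\ell_{11}+\ell_5\ell_6)^2$. For $k = 3$, we have $x_3 = \ell_6$, $Q_0z_3 = \ell_{13}$, $Q_1z_3 = \ell_{11}$, and $Q_0\ell_{12} = \ell_{11} + \ell_5\ell_6$. Proposition \ref{prop.Y} then gives $Y_6 = \ell_{12}^2 + \gamma(\ell_{14})$, which is the formula in the introduction.
\end{example}

\section{A multiplicative section of the spin${}^c$ orientation}\label{sec.section}

In this section, all spectra are localized at $2$. Let $R = \MSpin^c$, with its $E_\infty$-structure as a Thom spectrum, and let $\sigma \colon R \to \ku$ be the $E_\infty$ form of the Atiyah--Bott--Shapiro orientation (\cite{ABS}, \cite{Joachim}, \cite{AHR}). We write $\SP[X] = \Sigma^\infty_+X$.

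\subsection{A periodic section}
The infinite loop map $\CP^\infty \to \BSpin^c$ is the fiber of the map to $\BSO$. It induces an $E_\infty$-map $\SP[\CP^\infty] \to R$ whose composite with $R \to \MO$ factors through the augmentation $\SP[\CP^\infty] \to \SP$. The bottom cell of $\CP^\infty$ maps to a generator of $\pi_2R$ and of $\pi_2\ku$. We denote all of these classes by $\beta$. For an $E_\infty$-$\SP[\CP^\infty]$-algebra $X$, let
\[
LX = X[1/\beta] \times_{X[1/2\beta]} X[1/2],
\]
and put $R' = \tau_{\geq 0}LR$.

\begin{lemma}\label{lem.periodic}
There is a map of $E_\infty$-$\SP[\CP^\infty]$-algebras $\ku \to R'$. The map $R \to R'$ is an isomorphism on $\pi_0$. Its fiber is connective, with homotopy groups $M_n$ in exact sequences
\[
0 \to D_n \to M_n \to T^c_n \to 0.
\]
Here $M_n \to T^c_n \subset \pi_nR$ is induced by the inclusion of the fiber, and $D_n$ is a divisible torsion group which vanishes for odd $n$.
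\end{lemma}
\begin{proof}
The map $\SP[\CP^\infty] \to \ku$ is a rational equivalence. It is also an equivalence after inverting $\beta$, by Snaith's theorem \cite{Snaith}. This gives $\ku \to L\ku \simeq L\SP[\CP^\infty] \to LR$, which lifts to $R'$.

Let $\Lambda = \ZZ_{(2)}[\beta,y_1^c,y_2^c,\dots]$. By Theorem \ref{thm.spinc} and the Mayer--Vietoris sequence, $\pi_*LR$ is $\Lambda$ in even degrees and a desuspension of $\Lambda/(2^\infty,\beta^\infty)$ in odd degrees. The map $\pi_*R \to \pi_*LR$ is the projection onto $\Lambda$, with kernel $T^c$. The claims follow, with $D_n$ the part of $\Lambda/(2^\infty,\beta^\infty)$ of degree $n+2$.
\end{proof}

\subsection{Change of base}
Let $\SP[\beta] = \SP[\Omega S^3]$, with the $E_2$-structure given by $\Omega S^3 = \Omega^2\mathbb{HP}^\infty$. The generator of $H^4(\mathbb{HP}^\infty;\ZZ)$ gives an $E_2$-map $\SP[\beta] \to \SP[\CP^\infty]$; the resulting map to $\ku$ appears in \cite{LurieRot}. Base change along an $E_2$-map is monoidal, so
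\[
A = R \otimes_{\SP[\beta]} \ku
\]
is an $E_1$-$R$-algebra which receives an $E_1$-map from $\ku$. Lemma \ref{lem.periodic} gives a map of $E_1$-$R$-algebras $A \to R'$, and we will lift it to $R$.

The $E_1$-ring $\SP \otimes_{\SP[\beta]} \ku$ has underlying spectrum $\ku/\beta$, so it is $\HZ$. The $E_2$-maps from $\SP[\beta]$ to $\HZ$ and to $\MO$ both factor through $\SP$. Therefore
\begin{equation}\label{eq.basechange}
\HZ \otimes_R A \simeq \HZ \wedge \HZ \qquad \text{and} \qquad \MO \otimes_R A \simeq \MO \wedge \HZ,
\end{equation}
as $E_1$-algebras over $\HZ$ and $\MO$, respectively.

\begin{lemma}\label{lem.smooth}
For $n \geq 1$, every map of $E_1$-$R$-algebras $A \to \tau_{\leq n-1}\MO$ lifts to $\tau_{\leq n}\MO$.
\end{lemma}
\begin{proof}
By \eqref{eq.basechange}, we may replace $A$ by the $E_1$-$\MO$-algebra $\MO \wedge \HZ$. This algebra is $E_\infty$, and its homotopy ring $\MO_* \otimes H_*\HZ$ is polynomial over $\MO_*$ on generators of degrees $m_i > 0$, finitely many in each degree. Each generator defines a map from the free $E_1$-algebra $\MO \wedge \SP[\Omega S^{m_i+1}]$. The product of these maps is an equivalence of $E_1$-$\MO$-algebras
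\[
\MO \wedge \SP[\Omega Z] \simeq \MO \wedge \HZ,
\]
where $Z$ is the weak product of the spheres $S^{m_i+1}$.

For an $E_\infty$-$\MO$-algebra $G$, maps of $E_1$-$\MO$-algebras $\MO \wedge \SP[\Omega Z] \to G$ are therefore the same as pointed maps $Z \to \mathrm{BGL}_1G$. The target is an infinite loop space, and $Z$ is stably a wedge of spheres of dimensions at least $2$. So the set of homotopy classes is a product of positive-degree homotopy groups of $G$, naturally in $G$. The map $\tau_{\leq n}\MO \to \tau_{\leq n-1}\MO$ is surjective on homotopy groups.
\end{proof}

\subsection{Proof of Theorem \ref{thm.section}}
Consider the relative Postnikov tower of $E_\infty$-rings
\[
R \to \cdots \to R_1 \to R_0 \to R_{-1} = R',
\]
in which the fiber of $R_n \to R_{n-1}$ is $\Sigma^n\mathrm{H}M_n$. Its limit is $R$, and $\tau_{\leq n}R_n = \tau_{\leq n}R$. Each map $R_n \to R_{n-1}$ is an $n$-small extension in the sense of \cite[Section 7.4.1]{HA}. This is automatic for $n \geq 1$. For $n = 0$, it holds because $M_0$ is a divisible torsion group, so that $M_0 \otimes M_0 = 0$. By \cite[Theorem 7.4.1.26]{HA}, these maps are square-zero extensions, and a map of $n$-small extensions induces a map of the corresponding derivations.

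Suppose that we have lifted $A \to R'$ to a map of $E_1$-$R$-algebras $A \to R_{n-1}$. The obstruction to lifting it to $R_n$ is the homotopy class of a map from $A$ to the trivial extension $\HZ \vee \Sigma^{n+1}\mathrm{H}M_n$ over $\HZ$. Such maps are classified by the cohomology of the bar construction on the augmented algebra $\HZ \otimes_R A$. By \eqref{eq.basechange}, this bar construction is $\mathrm{THH}(\ZZ)$. So the obstruction is a class
\[
o_n \in \mathcal{H}^{n+2}(M_n), \qquad \text{where } \mathcal{H}^i(M) = \pi_0\,\mathrm{Map}_{\HZ}(\mathrm{THH}(\ZZ), \Sigma^i\mathrm{H}M).
\]

By B\"okstedt's theorem (\cite{Bokstedt}, \cite{BCS}), the positive-degree homotopy of $\mathrm{THH}(\ZZ)$ consists of the groups $\ZZ/j$ in degrees $2j-1$. If $n$ is even, it follows that
\[
\mathcal{H}^{n+2}(D_n) = \mathrm{Ext}(\mathrm{THH}_{n+1}(\ZZ), D_n) = 0,
\]
since $D_n$ is divisible. If $n$ is odd, then $D_n = 0$. In either case, $\mathcal{H}^{n+2}(M_n) \to \mathcal{H}^{n+2}(T^c_n)$ is injective. In particular, $o_0 = 0$, since $T_0^c = 0$.

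Now let $n \geq 1$. By Lemma \ref{lem.torsion}, $T^c_n \to \MO_n$ is an injection of $\FF$-vector spaces, so it splits. Hence
\[
\mathcal{H}^{n+2}(M_n) \to \mathcal{H}^{n+2}(\MO_n)
\]
is injective. The maps $R_n \to \tau_{\leq n}R \to \tau_{\leq n}\MO$ form a map of towers, which on fibers is the map $M_n \to T^c_n \to \MO_n$. By naturality, the image of $o_n$ is the obstruction to lifting $A \to R_{n-1} \to \tau_{\leq n-1}\MO$ to $\tau_{\leq n}\MO$. This vanishes by Lemma \ref{lem.smooth}, so $o_n = 0$.

Passing to the limit gives a map of $E_1$-$R$-algebras $A \to R$, and hence a map $s \colon \ku \to R$ of $E_1$-$\SP[\beta]$-algebras. The composite $\sigma s$ is an $E_1$-endomorphism of $\ku$ which fixes $\beta$, so it is an equivalence. Then $s \circ (\sigma s)^{-1}$ is the required section, and Theorem \ref{thm.section} is proved.

\begin{remark}\label{rem.sharp}
There is no $H_\infty$ section. Any section sends $\zeta_1^2 \in H_2\ku$ to the nonzero class $\ell_1^2 \in H_2R$. In $H_*\MO$, the Dyer--Lashof operation $Q^4$ takes $\ell_1$ to $\ell_5$ modulo decomposables \cite{Priddy}. So $Q^8(\ell_1^2) = (Q^4\ell_1)^2$ is indecomposable in $H_*R$, whereas every element of $H_{10}\ku$ is decomposable.
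\end{remark}

\end{document}
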